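\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\spinc}{\mathrm{Spin}^c}

\begin{document}

\title{Symplectic Hyperbolic 4-Manifolds and Seiberg-Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper constructs a symplectic form on a closed real hyperbolic
4-manifold. LeBrun's conjecture, that the Seiberg-Witten invariants of every
closed hyperbolic 4-manifold vanish, is therefore false.
\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

In this paper we build a symplectic form on a closed 4-manifold of constant
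curvature $-1$. The starting point is a compact Coxeter cube in $\HH^4$. The
manifolds which it tiles include branched covers of a product of two
surfaces, and the branch locus is a Lagrangian 2-complex made of products of
trivalent graphs. We factor such a cover into three covers, each branched
along Lagrangian tori. If the tori can be oriented so that all their
intersections are positive, one can hope to make them symplectic and to lift
the symplectic form one step at a time. We show that this can be done.

The plan has a parallel in the gluing theory of Carey and Wang \cite{CW}. They
recover the Seiberg-Witten invariant of a single $\spinc$ structure from the
pieces of a 4-manifold, together with the way in which the $\spinc$
structures on the pieces are matched. On a neck $F\times S^1$ with an extremal
non-torsion $\spinc$ structure their Floer group has rank one \cite{MW}. One
therefore expects an invariant $\pm1$ to survive cutting and pasting along
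surfaces, provided that the extremal structures match globally. For a branched
cover, matching them means orienting the branch surfaces. Our surfaces cross
one another, so the necks are not disjoint, and we work with
symplectic forms instead of monopoles. The formula of \cite{CW} is
needed only for the second part of Theorem \ref{Theorem:2}.

Here is an outline. Section 2 reviews two standard operations on symplectic
forms, in the versions that we need. Section 3 describes the cube, the branch
locus and the three covers, and solves the orientation problem on the
graphs. Section 4 lifts the symplectic form and proves our main result.

\begin{The}\label{Theorem:1}
Let $\Gamma$ be the group generated by the reflections in the facets of the
compact hyperbolic 4-cube of Proposition \ref{cube}. Then $\Gamma$ has a
torsion-free normal subgroup $\Gamma'$ of finite index such that the closed
hyperbolic 4-manifold
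\[
X=\HH^4/\Gamma'
\]
admits a symplectic form. It admits one for each of its two orientations.
\end{The}

Section 5 draws the consequences for gauge theory.

\begin{The}\label{Theorem:2}
Let $X'$ be a connected finite cover of $X$, and let $\s$ be the canonical
$\spinc$ structure of the lifted symplectic form.
\begin{enumerate}
\item We have $b_2^+(X')>1$ and $SW_{X'}(\s)=\pm1$.
\item Suppose that a connected hypersurface $Y$ separates $X'$ and that
$c_1(\s|_Y)$ is non-torsion. Then the relative invariant of each side spans an
infinite cyclic direct summand of the Floer group
$HF^{SW}_{*,[K]}(\pm Y,\pm\s|_Y)$ of \cite{CW}. Here $K\subset H^1(Y,\Z)$ is
generated by the classes which extend over one of the two sides.
\end{enumerate}
\end{The}

LeBrun \cite{Le} conjectured that the Seiberg-Witten invariants of all closed
hyperbolic 4-manifolds vanish, which would exclude symplectic forms on them;
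see also Reid \cite{Re}. Theorem \ref{Theorem:2} disproves this conjecture.
The earlier computations known to us are vanishing theorems. Agol and Lin
\cite{AL}, and then Battista, Ferrari and Santoro \cite{BFS}, found hyperbolic
4-manifolds whose invariants vanish by gluing along L-spaces. Lin and Martelli
\cite{LM} proved vanishing for the Davis manifold. The closest precursor of our
construction is Martelli's description \cite{Ma} of a cusped hyperbolic
4-manifold as the complement of Lagrangian tori in a product of surfaces. It
suggested looking for a compact Coxeter polytope with the combinatorics of a
product of polygons. The two operations of Section 2 are due to Gompf
\cite{Go1}, \cite{Go2}; see also \cite{Au}.

\section{Symplectic forms and branched covers: review}

Let $M$ be a closed oriented smooth 4-manifold. We say that a differential form
vanishes on a surface if its pull-back to the surface is zero.

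\begin{Def}
A \emph{positive configuration} $B\subset M$ is a finite union of closed,
connected, oriented, embedded surfaces, called its components, which meet
transversely and positively and have no triple points.

A \emph{system of tubes} identifies a neighbourhood of each component with a
disc bundle in its oriented normal bundle, equipped with a metric and a
unitary connection. Near a double point we require a chart
$(\zeta_1,\zeta_2)\in\C^2$ in which the two components are the oriented axes
and the two tubes are products with the trivial connection. On each tube we
write $r$ for the fibre norm and $\alpha$ for the connection form.

A finite branched cover $\pi:\tilde M\to M$ is \emph{simple along $B$} if it
is unbranched off $B$, has the local form $(x,w)\mapsto(x,w^2)$ over the
smooth points of $B$, and has the local form
$(w_1,w_2)\mapsto(w_1^2,w_2^2)$ over the double points. These charts, taken
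with respect to the tubes, define the smooth structure of $\tilde M$.
\end{Def}

\begin{Lem}\label{branch}
Let $\omega$ be a symplectic form on $M$, inducing its orientation, which is
positive on the components of a positive configuration $B$. Let $\pi$ be
simple along $B$, and let $\rho(r)$ be a cut-off function which equals $1$
near $r=0$ and is supported inside the tubes. Then
\[
\tau=\sum_{\text{tubes}}\pi^*d\bigl(\rho(r)\,r\alpha\bigr)
\]
is smooth on $\tilde M$, and $\pi^*\omega+t\tau$ is symplectic for all small
$t>0$.
\end{Lem}
\begin{proof}
Locally $\pi^*(r\alpha)=|w|^2(2\,d\arg w+a)$ with $a$ a 1-form on the base,
so $\tau$ is smooth. Consider
\[
(\pi^*\omega+t\tau)^2=(\pi^*\omega)^2+2t\,\pi^*\omega\wedge\tau+t^2\tau^2 .
\]
The first term is non-negative, and it is positive off $\pi^{-1}(B)$. Over a
smooth point of $B$ the form $\pi^*\omega$ equals $\omega|_B$ and $\tau$ is a
positive area form in $w$, so $\pi^*\omega\wedge\tau>0$. Near a point over a
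double point we have $\tau=4(dA_{w_1}+dA_{w_2})$. Hence $\tau^2>0$ there, and
\[
\pi^*\omega\wedge\tau
=16\,(c_1|w_1|^2+c_2|w_2|^2)\,dA_{w_1}\wedge dA_{w_2}\ge0,
\]
where $c_1,c_2>0$ are the coefficients of $dA_{\zeta_1},dA_{\zeta_2}$ in
$\omega$. The lemma follows by compactness.
\end{proof}

The second operation makes some Lagrangian surfaces symplectic and keeps others
Lagrangian. Let $S\subset M$ be a finite piecewise smooth graph, possibly
empty. A \emph{face} is a compact, connected, oriented, smoothly immersed
surface whose piecewise smooth boundary lies in $S$ and whose interior is
embedded in $M\setminus S$.

\begin{Lem}\label{perturb}
Consider finitely many faces whose interiors meet only in finitely many
transverse double points. Let $\xi\in H^2(M,S;\R)$ and let $\beta$ be a 1-form
defined near $S$. Suppose that each face $F$ is of one of two kinds:
\begin{enumerate}
\item \emph{active}: $\xi(F)>0$, and $d\beta|_F>0$ along $\partial F$;
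\item \emph{passive}: $\xi(F)=0$, and $\beta|_F=0$ near $\partial F$.
\end{enumerate}
Then there is a closed 2-form $\eta$ on $M$ which is positive on the active
faces, vanishes on the passive faces, and equals $c\,d\beta$ near $S$ for a
constant $c>0$.
\end{Lem}
\begin{proof}
Represent $\xi$ by a closed form $\nu$ which is zero near $S$. Choose a cut-off
function $\chi$, equal to $1$ near $S$, such that $\chi\beta$ vanishes on the
passive faces. For small $c>0$ the form $\eta_0=\nu+c\,d(\chi\beta)$ has
positive integral over each active face and zero integral over each passive
face.

On each face choose a 2-form $\sigma_F$ which agrees with $\eta_0$ near
$\partial F$ and has the same integral. Take it positive if $F$ is active and
zero if $F$ is passive. Then $\sigma_F-\eta_0|_F=d\kappa_F$, where $\kappa_F$
has compact support in the interior of $F$. Choose a tubular neighbourhood of
this interior whose fibres contain the other faces near the double points.
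Pull $\kappa_F$ back to it and cut off in the normal direction. The extension
is zero near $S$ and vanishes on all other faces. Put
$\eta=\eta_0+\sum_F d\kappa_F$.
\end{proof}

\begin{Rem}\label{PL}
We shall compare smooth structures through their piecewise linear (PL)
structures, using three standard facts.
\begin{enumerate}
\item Let $L$ be a 2-dimensional subpolyhedron of a PL 4-manifold $M$. A finite
cover of $M\setminus L$ has a unique completion to a PL branched cover of $M$
\cite{Fox}. If $B\subset L$ is a subpolyhedron and the meridians of the
2-cells outside $B$ have trivial monodromy, then the completion is unbranched
off $B$. Indeed these meridians normally generate the kernel of
$\pi_1(M\setminus L)\to\pi_1(M\setminus B)$.
\item The smooth structure of a simple cover is compatible with this PL
structure, since both are obtained by attaching the same plumbing of disc
bundles to the cover of the exterior of $B$. The identification respects the
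preimage of any subpolyhedron which meets the tubes in a union of radial
segments.
\item Closed smooth 4-manifolds which are PL homeomorphic are diffeomorphic
\cite{Mu}, \cite{Ce}.
\end{enumerate}
\end{Rem}

\section{Hyperbolic covers of a product of surfaces}

\subsection{The Coxeter cube: existence, branch locus}

Index eight symbols by $\Z/8$ in the order
$a_1,b_1,b_2,a_3,a_4,b_4,b_3,a_2$, starting from $0$. Let $G$ be the
symmetric matrix with diagonal entries $1$, with
\[
G_{2n,2n+1}=-\frac1{\sqrt2},\qquad G_{2n,2n-1}=-\frac12,\qquad
G_{2n,2n+3}=-\frac{1+\sqrt2}2,
\]
and with all other entries $0$. The entries less than $-1$ belong to the four
pairs
\begin{equation}\label{pairs}
\{a_1,a_3\},\quad\{a_2,a_4\},\quad\{b_1,b_3\},\quad\{b_2,b_4\}.
\end{equation}
The rest of the Coxeter diagram is the cycle
\begin{equation}\label{cycle}
a_1\overset{4}{-}b_1\overset{3}{-}b_2\overset{4}{-}a_3\overset{3}{-}
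a_4\overset{4}{-}b_4\overset{3}{-}b_3\overset{4}{-}a_2\overset{3}{-}a_1 .
\end{equation}
Hyperbolic Coxeter cubes are classified in \cite{JT}. We verify directly the
one case that we use.

\begin{Pro}\label{cube}
$G$ is the Gram matrix of a compact Coxeter polytope in $\HH^4$. It is a
combinatorial 4-cube, and (\ref{pairs}) lists its pairs of opposite facets.
\end{Pro}
\begin{proof}
Separating even from odd indices gives
$G=\left(\begin{smallmatrix}I&-N\\-N^T&I\end{smallmatrix}\right)$ with $N$
circulant. The singular values of $N$ are
\[
\Bigl|\frac1{\sqrt2}+\frac{z^{-1}}2+\frac{1+\sqrt2}2\,z\Bigr|,\qquad z^4=1,
\]
that is, $1+\sqrt2,1,1,1$. Thus $G$ has eigenvalues
$2+\sqrt2,2,2,2,0,0,0,-\sqrt2$, and signature $(4,1)$.

By Vinberg \cite{Vi}, an indecomposable symmetric matrix of this signature,
with diagonal entries $1$ and non-positive entries elsewhere, is the Gram
matrix of a convex polyhedron in $\HH^4$. Moreover the faces of the polyhedron
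correspond to the positive definite principal submatrices. A set of facets
containing a pair from (\ref{pairs}) is not positive definite. Any other set
spans in (\ref{cycle}) a union of paths, none of which contains the string of
labels $4,3,4$. Such a path has type $A_1,A_2,B_2,B_3$ or $F_4$, so the set is
positive definite. The faces are therefore those of a cube. In particular each
edge has two vertices in $\HH^4$, so the polyhedron is compact.
\end{proof}

Let $\Gamma$ be the reflection group of this cube. Let $Q$ be the reflection
group of a hyperbolic quadrilateral with angles $\pi/3,\pi/2,\pi/3,\pi/2$:
\[
Q=\langle a_1,\dots,a_4\mid a_j^2,\ (a_1a_2)^3,\ (a_2a_3)^2,\ (a_3a_4)^3,\
(a_4a_1)^2\rangle .
\]
Replacing each label $4$ in (\ref{cycle}) by $2$ gives a surjection
$\Gamma\to Q\times Q$, in which the $b_j$ generate the second factor. Identify
the cube with the product of two quadrilaterals by barycentric subdivision.
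This gives an equivariant simplicial map
\begin{equation}\label{fold}
\HH^4\longrightarrow\HH^2\times\HH^2,
\end{equation}
which is the quotient by the kernel of $\Gamma\to Q\times Q$.

In the tiling of $\HH^2$ by quadrilaterals, let $\Theta_j$ be the union of
the sides of type $a_j$. It is a trivalent graph. Its \emph{vertices} are
corners of angle $\pi/3$. Each \emph{edge} consists of two sides, which meet
at a right-angled corner called its \emph{midpoint}. Since opposite sides of a
tile are disjoint,
\begin{equation}\label{disjoint}
\Theta_1\cap\Theta_3=\emptyset=\Theta_2\cap\Theta_4 .
\end{equation}
Call $j$ and $k$ \emph{partners} if $\{j,k\}$ is $\{1,4\}$ or $\{2,3\}$. In
that case $\Theta_j$ and $\Theta_k$ meet exactly at their midpoints, where
they cross. Each component of the complement of $\Theta_j\cup\Theta_k$ is an
\emph{octagon}, formed by the four tiles around a right-angled corner of the
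other kind. Its boundary passes alternately through four vertices and four
midpoints.

Primes will refer to the second factor, where we set
\[
\Theta_1'=\Theta_1,\qquad\Theta_2'=\Theta_3,\qquad
\Theta_3'=\Theta_2,\qquad\Theta_4'=\Theta_4 .
\]
The stabiliser in $\Gamma$ of a point of the cube is generated by the
reflections in the facets through that point. It injects into $Q\times Q$
unless two of these facets are joined by a label $4$. So the branch locus of
(\ref{fold}) is
\[
L=L_1\cup\dots\cup L_4,\qquad L_j=\Theta_j\times\Theta_j',
\]
and the local degree over a generic point of $L$ is two.

A \emph{square} of $L_j$ is the product of an edge of $\Theta_j$ and an edge
of $\Theta'_j$. By (\ref{disjoint}), distinct pieces $L_j$ and $L_k$ are
disjoint unless $j$ and $k$ are partners. If they are partners, each square of
$L_j$ meets $L_k$ only at its centre, where it crosses one square of $L_k$
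transversely.

\subsection{The graphs: colours and orientations}

\begin{Lem}\label{colour}
The edges of the graphs $\Theta_j$ can be coloured $0,1,2$, invariantly under
an orientation-preserving subgroup of finite index in $Q$, so that:
\begin{enumerate}
\item the three edges at each vertex have different colours;
\item edges which cross have the same colour;
\item the colours have the same cyclic order at the two ends of each edge;
\item the midpoints around each octagon have colours $c,c',c,c'$ with
$c\ne c'$.
\end{enumerate}
\end{Lem}
\begin{proof}
Define a homomorphism $\lambda$ from $Q$ to the permutations of $\{0,1,2\}$ by
\[
\lambda(a_1)=\lambda(a_4)=(1\,2),\qquad\lambda(a_2)=\lambda(a_3)=(0\,1).
\]
The midpoints correspond to the cosets $g\langle a_1,a_4\rangle$ and
$g\langle a_2,a_3\rangle$. Give them the colours $\lambda(g)(0)$ and
$\lambda(g)(2)$ respectively, and give each edge the colour of its midpoint.
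The colouring is invariant under $\ker\lambda$ and satisfies (2). The groups
$\langle a_1,a_2\rangle$ and $\langle a_3,a_4\rangle$ map isomorphically onto
the permutation group, which gives (1). The half-turn about any right-angled
corner lies in $\ker\lambda$. Applied to the midpoint of an edge this gives
(3), and applied to the centre of an octagon it gives (4).
\end{proof}

We call $\{c,c'\}$ the \emph{type} of the octagon. Each half of an edge of
colour $c$ separates octagons of the two different types which contain $c$.

Let $\Sigma_0$ be the quotient of $\HH^2$ by a torsion-free subgroup of finite
index in $\ker\lambda$, chosen so that the closed octagons embed. Let
$\Sigma\to\Sigma_0$ be the cover with group $H_1(\Sigma_0;\Z/2)$. Every class
in $H^1(\Sigma_0;\Z/2)$ pulls back to zero on $\Sigma$. From now on the graphs
lie in $\Sigma$, and $L$ lies in
\[
X_0=\Sigma\times\Sigma,
\]
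which carries the sum $\omega_0$ of the two area forms.

Near each vertex of $\Theta_j$ choose coordinates $(x,y)$ in which the area
form is $dx\wedge dy$. Move the graph so that the edges coloured $1$ and $2$
form $\{y=0\}$ and the edge coloured $0$ is $\{x=0,\ y\ge0\}$. We do this for
each $j$ separately. The sides of the squares of $L_j$ miss the other pieces,
so the effect on $L$ is an ambient PL isotopy. The edges coloured $1$ and $2$
now form a smooth closed 1-manifold $P_j$, whose components we call
\emph{circles}. We call the edges coloured $0$ \emph{arcs}.

For oriented curves $c_1,c_2$ which are transverse at a point, let
$[c_1,c_2]=\pm1$ be the sign of their pair of tangent vectors. In $X_0$ we have
\begin{equation}\label{sign}
(c_1\times c_1')\cdot(c_2\times c_2')=-[c_1,c_2]\,[c_1',c_2'] .
\end{equation}
Fix an ordered pair of partners $(j,k)$, and orient the arcs and circles of
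$\Theta_j$ and $\Theta_k$. The \emph{sign of a vertex} is $[e,\gamma]$, where
$e$ is the arc and $\gamma$ the circle at that vertex. The \emph{sign of a
midpoint} is $[c_j,c_k]$, where $c_j\subset\Theta_j$ and $c_k\subset\Theta_k$
are the curves through it.

\begin{Lem}\label{orient}
Let $(j,k)$ be partners and let $\kappa=\pm1$.
\begin{enumerate}
\item The arcs and circles of $\Theta_j$ and $\Theta_k$ can be oriented so
that all midpoints have sign $\kappa$ and all vertices have sign $+1$.
\item They can also be oriented so that all midpoints have sign $\kappa$ and
the two ends of each arc have opposite signs.
\item There is a smooth function $u_j$ on $\Sigma$ with regular zero set
$P_j$, equal to $\pm y$ near the vertices of $\Theta_j$. There is a continuous
function $v_j$ which vanishes exactly on the edges of $\Theta_j$ coloured $0$
or $1$, and changes sign across them.
\item The product $u_ju_k$ has one and the same non-zero sign on the interiors
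of all arcs of $\Theta_j$ and $\Theta_k$.
\end{enumerate}
\end{Lem}
\begin{proof}
Prescribe signs at the vertices and midpoints of $\Theta_j\cup\Theta_k$ in
$\Sigma_0$. Near any point of this graph there are exactly two choices of
orientations with the prescribed sign. These choices form a double cover of the
graph. If it is trivial over the boundary of every octagon, then it extends
over $\Sigma_0$ and has a section on $\Sigma$.

Traverse the boundary of an octagon anticlockwise. It turns left at each
corner. So the double cover is trivial over it precisely when the prescribed
values of $[\text{incoming curve},\text{outgoing curve}]$ have product $1$.
An octagon of type $\{1,2\}$ has corners only at its four midpoints. The other
octagons have corners at their four vertices too. The order of the two curves
differs from the one defining the sign at two of the midpoints and, in the
second case, at two of the vertices. The condition is therefore that the
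prescribed signs at the corners have product $1$. This proves (1).

For (2), consider a midpoint of colour $0$. The four half-arcs at it end at
four vertices, and the four octagons around it have alternately the types
$\{0,1\}$ and $\{0,2\}$. Give two consecutive vertices equal signs if the
octagon between them has type $\{0,1\}$, and opposite signs otherwise. Then
the two ends of each arc have opposite signs. Every vertex belongs to exactly
one such midpoint. In an octagon of type $\{0,c\}$ the four vertices fall into
two pairs with the same product of signs, so the condition holds again.

The edges of two given colours form a mod 2 cycle pulled back from
$\Sigma_0$. It bounds in $\Sigma$, which gives (3). On passing from one
octagon to an adjacent one, the sign of $u_ju_k$ changes exactly when the edge
crossed has colour $1$ or $2$. This is also exactly when one of the two
octagons has type $\{1,2\}$. So $u_ju_k$ has a fixed sign on all octagons of
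the other two types, and (4) follows.
\end{proof}

The lemma applies equally to the second factor. Changing signs if necessary, we
arrange for all partners $j,k$ that
\begin{equation}\label{usign}
u_ju_k>0\quad\text{and}\quad u_j'u_k'<0
\end{equation}
on the interiors of the arcs of $\Theta_j\cup\Theta_k$ and of
$\Theta_j'\cup\Theta_k'$ respectively.

\subsection{The tower of covers}

Each square has a pair of colours $(c,c')$. We say that it is of
\emph{kind I} if both are non-zero, of \emph{kind II} if exactly one is zero,
and of \emph{kind III} if both are zero. Crossing squares have the same
colours. The squares of kind I form tori $\gamma\times\gamma'$. Those of kind
II form annuli $e\times\gamma'$ and $\gamma\times e'$. Those of kind III are
the products $e\times e'$ of two arcs.

Put $A_j=(\Z/2)^3$ and $A=A_1\oplus\dots\oplus A_4$. The winding numbers mod 2
of the functions
\[
u_j+iu_j',\qquad v_j+iu_j',\qquad u_j+iv_j'\qquad(j=1,\dots,4)
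\]
define a homomorphism $\Phi:\pi_1(X_0\setminus L)\to A$. It sends a meridian
of a square of $L_j$ to an element of $A_j$ which depends only on the colours:
\begin{equation}\label{table}
\begin{array}{c|cccc}
\text{colours}&c,c'\ne0&c=0,\ c'\ne0&c\ne0,\ c'=0&c=c'=0\\ \hline
\Phi&(1,*,*)&(0,1,0)&(0,0,1)&(0,0,0)
\end{array}
\end{equation}
In particular $\Phi$ is onto. Let $X_2\to X_0$ be the branched cover with deck
group $A$ that it defines. Let $X_1$ be the intermediate cover given by the
first entry of each $A_j$:
\[
X_1=\{(z,w_1,\dots,w_4)\in X_0\times\C^4:\ w_j^2=(u_j+iu_j')(z)\}.
\]

Let $\Gamma_0\subset\Gamma$ be the preimage of $\pi_1(X_0)\subset Q\times Q$,
so that $\HH^4/\Gamma_0=X_0$. Since $\HH^4$ is simply connected, $\Gamma_0$ is
the quotient of $\pi_1(X_0\setminus L)$ by the normal subgroup generated by
the second powers of the meridians. Hence $\Phi$ descends to $\Gamma_0$. By
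Selberg's lemma its kernel contains a torsion-free normal subgroup $\Gamma'$ of
finite index in $\Gamma$. We obtain regular PL branched covers
\[
X=X_3=\HH^4/\Gamma'\longrightarrow X_2\longrightarrow X_1
\longrightarrow X_0 .
\]
Let $B_1\subset X_0$, $B_2\subset X_1$ and $B_3\subset X_2$ be the preimages of
the squares of kinds I, II and III respectively. By (\ref{table}), the map
$X_n\to X_{n-1}$ has local degree two over generic points of $B_n$, and local
degree one over generic points of the other lifted squares.

\section{Construction of the symplectic form}

\subsection{The first cover: orientations, areas}

For each pair of partners $j<k$, orient the circles in the first factor by
Lemma \ref{orient}(2) with $\kappa=1$. Orient those in the second factor by
Lemma \ref{orient}(1) with $\kappa=-1$. By (\ref{sign}), the product
orientations make $B_1$ a positive configuration.

Choose collars of the circles of $\Theta_j$ with normal coordinate $u_j$. Let
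their projections be given by $x$ near the vertices and by the partner function
$u_k$ near the midpoints. Do the same in the second factor. The products of
these collars form a system of tubes for $B_1$, with fibre coordinate
$u_j\pm iu_j'$ and trivial connection. The cover $X_1\to X_0$ is simple along
$B_1$.

At a corner of a square we have coordinates $(x_1,y_1,x_2,y_2)$ on $X_0$. Above
it we use coordinates $(x_1,x_2,w)$ on $X_1$, where $w^2=y_1+iy_2$. The two
annuli $e\times\gamma'$ and $\gamma\times e'$ at this corner lift to the
transverse planes
\begin{equation}\label{planes}
\Pi_1=\{x_1=0,\ w\in\R\},\qquad \Pi_2=\{x_2=0,\ w\in e^{i\pi/4}\R\}.
\end{equation}
The square $e\times e'$ lifts to the two sectors
\begin{equation}\label{sectors}
\{x_1=x_2=0,\ w\in\pm\Delta\},\qquad \Delta=\{0\le\arg w\le\pi/4\}.
\end{equation}
Along its whole boundary each annulus is a union of normal rays, and these
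lift to lines. So $B_2$ is a union of smooth closed embedded surfaces with
transverse double points over the corners and the centres. Let
$S_2\subset X_1$ be the union of the sides of the lifted squares of kind III.

\begin{Lem}\label{B2}
$B_2$ can be oriented as a positive configuration. There is then a class
$\xi_2\in H^2(X_1,S_2;\R)$ which is positive on each face into which $S_2$ cuts
the components of $B_2$, and zero on each lifted square of kind III.
\end{Lem}
\begin{proof}
Fix partners $j<k$. In this proof we orient arcs and circles by Lemma
\ref{orient}(1) in both factors, with $\kappa=1$ in the first and $\kappa=-1$
in the second. Consider the open set
\[
U=\{u_ju_k>0\}\cup\{u_j'u_k'<0\}\subset X_0 .
\]
On the first part of $U$, the numbers $u_j+iu_j'$ and $u_k+iu_k'$ lie both in
the open right half-plane or both in the open left half-plane. On the second
part, one lies in the open upper half-plane and the other in the open lower
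half-plane. In either case their product $(w_jw_k)^2$ avoids $(-\infty,0]$.
Hence
\[
s=\operatorname{sign}\operatorname{Re}(w_jw_k)
\]
is locally constant on the preimage of $U$. By (\ref{usign}), $U$ contains the
interiors of the annuli in $L_j\cup L_k$. It also contains the squares of kind
III in $L_j\cup L_k$, apart from their corners.

Orient the lifts of the open annuli by $s$ times the product orientation.
Across the branch locus the projection to the annulus folds, and $s$ changes
sign because exactly one of $w_j,w_k$ does. So these orientations extend over
the closed surfaces.

Over a centre, the two sheets have the same value of $s$, and (\ref{sign})
gives the intersection sign $-(1)(-1)=1$. Over a corner, $s$ is constant on the
punctured sector over $\Delta$, including its two boundary rays in $\Pi_1$ and
$\Pi_2$. The linear map taking these rays to the positive $y_1$- and
$y_2$-axes preserves orientation. Thus the sign can be computed in $X_0$, where
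it is
\[
(e\times\gamma')\cdot(\gamma\times e')=[e,\gamma]\,[e',\gamma']=1 .
\]
So $B_2$ is a positive configuration.

Let $F$ be a component of $B_2$ over $e\times\gamma'$; the other case is
symmetric. Extend $e$ slightly beyond its ends, as the regular zero set of a
function $x$ which equals $\pm x_1$ near those ends. Near $F$ the set $\{x=0\}$
is a smooth oriented hypersurface in $X_1$. It contains $F$ and every lifted
square of kind III which meets $F$. Since $F$ is oriented, it is cut out in
this hypersurface by a second function $n$. Let $\varphi\ge0$ be a bump function
with small support about $0$ and with integral one. With the appropriate sign,
\[
\nu_F=\pm\varphi(x)\varphi(n)\,dx\wedge dn
\]
is a Thom form for $F$. It vanishes on $F$ and on all lifted squares of kind
III. On the other components of $B_2$ it is non-negative, with integral one
near each intersection with $F$.

Integration of $\sum_F\nu_F$ defines the class $\xi_2$. Each face in $B_2$
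contains a double point over a centre, so $\xi_2$ is positive on it.
\end{proof}

\subsection{The first cover: the symplectic form}

The squares of kind III need care. By (\ref{sectors}) they are normal to the
branch locus at their corners, where the form $\tau$ of Lemma \ref{branch} does
not vanish on them.

\begin{Pro}\label{first}
There is a symplectic form $\omega_1$ on $X_1$ for which $B_2$ is Lagrangian.
After an ambient PL isotopy preserving $B_2$, the lifted squares of kind III
have the following properties.
\begin{enumerate}
\item They are smooth and Lagrangian, and they meet $B_2$ cleanly along their
sides.
\item Near each corner there is a chart $(\zeta_1,\zeta_2)$ in which $B_2$
consists of the two axes. The two squares at this corner are products of rays
$\ell_1\times\ell_2$ and $m_1\times m_2$, with $\ell_1\ne m_1$ and
$\ell_2\ne m_2$.
\end{enumerate}
\end{Pro}
\begin{proof}
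\emph{Step 1.} We apply Lemma \ref{perturb} on $X_0$. The faces are the
squares, $S$ is the union of their sides, and the active faces are the squares
of kind I. We use the orientations chosen for $B_1$.

Take the bump function $\varphi$ to be even. Let
$\vartheta_j=\pm\varphi(u_j)\,du_j$ be the Thom form of $P_j$, the sign being
chosen on each circle. Then $\sum_j\pm\vartheta_j\wedge\vartheta_j'$ is a Thom
form for $B_1$, and integrating it defines $\xi\in H^2(X_0,S;\R)$. On a square
of $L_j$ only the terms of $j$ and of its partner can contribute. The partner
term contributes $1$ if the square is of kind I, and $0$ otherwise. The term of
$j$ vanishes on squares of kinds I and II, because $\vartheta_j$ vanishes on
$P_j$ and $\vartheta'_j$ on $P_j'$. Its integral over $e\times e'$ is a
multiple of $\int_e\vartheta_j$. This is, up to sign, half the sum of the signs
of the ends of $e$, which is zero by Lemma \ref{orient}(2). So $\xi$ is $1$ on
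the active faces and $0$ on the others.

Next we define $\beta$ near the sides of $L_j$. Choose a function $f$ on
$\Sigma$ which is zero on the arcs of $\Theta_j$ and equals $\pm x$ near each
vertex, with the sign that makes it increase along the circle. Choose a 1-form
$\theta$ which vanishes on the arcs and equals $df$ near the vertices, and for
which $\theta+df$ is positive along the circles. Choose $f',\theta'$ in the
same way for $\Theta'_j$, and put
\[
\beta=f\theta'-f'\theta .
\]
This vanishes on the squares of kinds II and III. On a square of kind I we
have $d\beta=df\wedge\theta'+\theta\wedge df'$. Along the sides this is
$df\wedge(\theta'+df')$ or $(df+\theta)\wedge df'$, and so it is positive. Near
a corner, $d\beta=\pm2\,dx_1\wedge dx_2$.

Let $\eta$ be given by Lemma \ref{perturb}, and fix $\epsilon>0$ so small that
$\omega=\omega_0+\epsilon\eta$ is symplectic. Then $\omega$ is positive on
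$B_1$ and vanishes on the squares of kinds II and III. Near each corner there
is a constant $\mu\ne0$ such that
\begin{equation}\label{split}
\begin{aligned}
\omega&=dx_1\wedge dy_1+dx_2\wedge dy_2+\mu\,dx_1\wedge dx_2\\
&=\mu\,dp_1\wedge dp_2-\mu^{-1}dy_1\wedge dy_2,
\end{aligned}
\end{equation}
where $p_1=x_1-y_2/\mu$ and $p_2=x_2+y_1/\mu$.

\emph{Step 2.} Apply Lemma \ref{branch} to get
$\omega_1=\pi^*\omega+t\tau$. Take the support of $\rho$ so small that it meets
the squares of kind III only well inside the charts (\ref{split}). Within the
tubes, the argument of $u_j+iu_j'$ is locally constant on each annulus. So
$\tau$ vanishes on $B_2$, and $B_2$ is Lagrangian. The lifted squares of kind
III are Lagrangian away from their corners.

\emph{Step 3.} Near a corner use the coordinates $p=p_1+ip_2$ and $w$. By
(\ref{split}),
\[
\omega_1=\mu\,dp_1\wedge dp_2+\sigma,\qquad
\sigma=\sigma_0+t\tau,\qquad\sigma_0=-\mu^{-1}\pi^*(dy_1\wedge dy_2).
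\]
Here $\sigma$ is a rotation-invariant area form on the $w$-disc. The planes
(\ref{planes}) become
\[
\Pi_1=\{p_1=0,\ w\in\R\},\qquad\Pi_2=\{p_2=0,\ w\in e^{i\pi/4}\R\},
\]
and the sectors (\ref{sectors}) become the graphs of $p=g_0(w)=iw^2/\mu$ over
$\pm\Delta$.

Let $D$ be one of the two sectors $\pm\Delta$, truncated just outside the
support of $\tau$. The map $g_0$ takes $D$ onto a quarter-disc $D'$, and
$g_0^*(\mu\,dp_1\wedge dp_2)=-\sigma_0$. Stokes' theorem gives
$\int_D\sigma=\int_D\sigma_0$. After a radial change of the coordinate $w$,
which preserves every ray, $\sigma$ is constant near $0$.

We claim that there is a diffeomorphism $g:D\to D'$ which is linear near $0$,
equals $g_0$ near the outer arc, and satisfies
\[
g^*(\mu\,dp_1\wedge dp_2)=-\sigma .
\]
First choose a diffeomorphism with the first two properties for which this
equation holds near $0$. The two sides of the equation are then area forms with
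the same integral, and they agree near $0$ and near the outer arc. Their
difference has a primitive which is zero near those sets and pulls back to zero
on the radial sides. The associated Moser vector field is tangent to the
sides, and its flow corrects the diffeomorphism. This proves the claim.

Replace the graph of $g_0$ by the graph of $g$, for both sectors at every
corner. The new graphs are Lagrangian. They meet $\Pi_1$ and $\Pi_2$ cleanly,
and only over the boundary rays of $D$. Near $0$ each is a linear quadrant,
spanned by a ray in $\Pi_1$ and a ray in $\Pi_2$. The rays belonging to
$\Delta$ and to $-\Delta$ are different, as their projections to the $w$-plane
are opposite. The splitting $\R^4=\Pi_1\oplus\Pi_2$ therefore gives the chart
in (2).

Finally, extend $g-g_0$ from the two sectors to a piecewise smooth function
$V(w)$ with compact support in the $w$-disc. Regard $V$ as a vector field in
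the $p$-direction, and cut it off in $p$ outside the region swept out by the
graphs. It is tangent to $\Pi_1$ and $\Pi_2$. Its flow is a piecewise smooth
isotopy which preserves $B_2$ and carries the old squares to the new ones.
\end{proof}

From now on we use the new squares. We transport $S_2$, $\xi_2$ and the
branched covers of $X_1$ by the isotopy. This does not change the PL type of
the tower $X\to X_2\to X_1$.

\subsection{The second and third covers}

By Remark \ref{PL}(1), the cover $X_2\to X_1$ is unbranched off $B_2$. By
(\ref{table}), the two meridians at each double point of $B_2$ map to
independent elements of $A$. So this cover is simple along $B_2$.

\begin{Pro}\label{second}
There is a symplectic form $\omega_2$ on $X_2$ for which $B_3$ is a union of
smoothly embedded Lagrangian surfaces of Euler characteristic zero, meeting in
transverse double points.
\end{Pro}
\begin{proof}
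By Proposition \ref{first} we can choose tubes for $B_2$, using the charts
given there at the corners, so that each lifted square of kind III meets each
tube in a union of radial segments over its sides. Choose the connections so
that these segments are parallel along the sides.

On a component $F$ of $B_2$, the graph $S_2$ consists of disjoint closed
curves. They are smooth except at the corners of the squares. Choose a 1-form
$\beta_F$ on $F$, defined near these curves, which vanishes on them and has
$d\beta_F>0$. To do so, take a primitive of an area form which equals
$|\zeta|^2d\arg\zeta$ near the corners, and subtract a closed form with the same
restriction to the curves. Near $S_2$ put
\[
\beta=\sum_F\rho(r_F)\,\mathrm{pr}_F^*\beta_F,
\]
where $\mathrm{pr}_F$ and $r_F$ are the projection and the fibre norm of the
tube of $F$. This form restricts to $\beta_F$ on $F$, since $F$ is a fibre of
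each tube that it crosses. It vanishes on the lifted squares of kind III, since
they project into their sides.

Apply Lemma \ref{perturb} with this $\beta$ and the class $\xi_2$ of Lemma
\ref{B2}. The faces in $B_2$ are active and the lifted squares of kind III are
passive. Adding a small multiple of the resulting form to $\omega_1$ makes
$B_2$ symplectic and keeps the squares Lagrangian. Lemma \ref{branch} now gives
$\omega_2$. Its correction term $\tau$ vanishes on $B_3$, because $\alpha$
vanishes on a parallel family of radial segments.

The preimage of a ray under $w\mapsto w^2$ is a line. Hence $B_3$ is smooth
across the sides of the squares. At a corner, $\ell_1\times\ell_2$ and
$m_1\times m_2$ lift to two transverse planes. The remaining double points are
the crossings at the centres. Each component of $B_3$ lies over a single
square in $X_1$, so it is embedded. It is tiled by squares with four around
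each corner, so its Euler characteristic is zero.
\end{proof}

\begin{Lem}\label{B3}
$B_3$ can be oriented as a positive configuration.
\end{Lem}
\begin{proof}
Let $Z\subset L_j$ be a square of kind III in $X_0$, and let $q\in X_2$ lie over
one of its corners. The stabiliser of $q$ in $A$ is $A_j$, and it permutes
transitively the eight lifts of $Z$ which contain $q$. These make up the two
planes of $B_3$ through $q$. There are exactly two ways to orient this pair of
planes so that the intersection is positive, and they are opposite to each
other. Since $A_j$ preserves the orientation of $X_2$, it acts on these two
choices through a character
\[
\chi_Z:A_j\longrightarrow\{\pm1\}.
\]

As $A$ is abelian, $\chi_Z$ does not depend on the choice of $q$ over the given
corner. It does not depend on the corner either. Indeed, by Lemma
\ref{colour}(3), any two corners of $Z$ have neighbourhoods in $(X_0,L)$ which
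are homeomorphic by a map preserving the orientation and the colours. The local
covers are determined by the values of $\Phi$ on meridians, and these depend
only on the colours. So this map lifts to an $A_j$-equivariant homeomorphism,
which preserves signs of intersection.

Let $Z^\dagger\subset L_k$ be the square which crosses $Z$. Let $\chi$ be the
character of $A$ which is $\chi_Z$ on $A_j$, is $\chi_{Z^\dagger}$ on $A_k$,
and is trivial on the other two summands. The group $A$ acts simply
transitively on the lifts of $Z$, and likewise on the lifts of $Z^\dagger$.
Choose one lift of each so that they cross, and orient these two so that the
crossing is positive. For $a\in A$, give their translates by $a$ the
transported orientations multiplied by $\chi(a)$.

All crossings over the centre are then positive. At a point $q$ as above, one
of the two positive orientations agrees with ours on a chosen lift of $Z$. Both
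transform under $A_j$ by $\chi_Z$, so they agree on all eight lifts. Thus the
intersection at $q$ is positive. It also follows that our orientations fit
together across the sides, since every side ends at a corner. The same holds
for $Z^\dagger$. The squares of kind III are partitioned into such pairs
$\{Z,Z^\dagger\}$, and different pairs are disjoint, so this orients all of
$B_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:1}]
Each component of $B_3$ is an oriented Lagrangian torus in $(X_2,\omega_2)$, so
it has self-intersection zero. It meets at least one other component, and all
intersections are positive. Hence the Poincar\'e dual of $[B_3]$ is positive on
every component. By Lemma \ref{perturb} with $S=\emptyset$, a small closed
perturbation of $\omega_2$ is a symplectic form which is positive on $B_3$.

The cover $X\to X_2$ is unbranched off $B_3$ and has local degree two over its
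smooth points. Over a double point, the local deck group is a quotient of
$(\Z/2)^2$ in which both meridians are non-trivial. If they were equal, the
link upstairs would be $\R P^3$, which is impossible since $X$ is a manifold.
So the cover is simple along $B_3$, and Lemma \ref{branch} gives a symplectic
form on it.

By Remark \ref{PL}(2), applied at each of the three steps, this smooth
manifold is PL homeomorphic to $\HH^4/\Gamma'$. By Remark \ref{PL}(3) it is
diffeomorphic to it. Finally, $\Gamma'$ is normal in $\Gamma$, so a reflection
in $\Gamma$ induces an orientation-reversing isometry of $X$. Pulling back by
it gives a symplectic form for the other orientation.
\end{proof}

\begin{Rem}
The identity $c_1^2=2\chi+3\sigma$ gives a numerical check. Here $\sigma(X)=0$,
and the orbifold Euler characteristic of the cube is $11/144$. The canonical
class of a simple cover is the pull-back of $K+\frac12B$, where $K$ is the
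canonical class below. At each step $B$ is a union of Lagrangian tori for the
preceding form, so $K\cdot B=0$, and $B^2$ is twice the number of double
points. Count the contributions to $c_1^2(X)$ per cube. The class of $X_0$
gives $2(1/6)^2$. The two vertices of type $B_2\times B_2$, which lie over the
centres of squares, give $2/64$ each. The four vertices of type $F_4$, which
lie over the corners, give $(8+2)/1152$ each. The total is
\[
\frac{64+72+40}{1152}=2\cdot\frac{11}{144},
\]
as it must be.
\end{Rem}

\section{Seiberg-Witten invariants and gluing formulae}

\begin{proof}[Proof of Theorem \ref{Theorem:2}]
The map $X'\to\Sigma\times\Sigma$ has positive degree, so
\[
b_2^+(X')\ge b_2^+(\Sigma\times\Sigma)>1 .
\]
Taubes \cite{Ta} proved that on a closed symplectic 4-manifold with $b_2^+>1$
the canonical $\spinc$ structure has invariant $\pm1$. This gives (1).

For (2), write $X'=X_+\cup_YX_-$, and let $\s_\pm$ be the restrictions of $\s$.
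Let
\[
\phi_\pm\in HF^{SW}_{*,[K]}(\pm Y,\pm\s|_Y)
\]
be the images of the relative invariants $SW_{X_\pm}(\s_\pm,1)$. The structure
$\s$ is obtained from $\s_+$ and $\s_-$ by a gluing parameter
$[u]\in H^1(Y,\Z)/K$, which acts on these groups by an automorphism. As
$c_1(\s|_Y)$ is non-torsion, Theorem 1.2 of \cite{CW} expresses the invariant
of this single $\spinc$ structure as an integer-valued pairing,
\[
SW_{X'}(\s)=\langle[u]\phi_+,\phi_-\rangle .
\]
By (1) the pairing is $\pm1$. So each of $\phi_+$ and $\phi_-$ is sent to a
generator by a homomorphism to $\Z$, and hence spans an infinite cyclic direct
summand.
\end{proof}

Hypersurfaces as in (2) do exist. A component $F$ of the preimage of $B_3$ in
$X$ is a symplectic surface of self-intersection zero. It covers a torus with
branching, so its genus $g$ is at least two. By the adjunction formula,
$|\langle c_1(\s),[F]\rangle|=2g-2$. The boundary of a tubular neighbourhood of
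$F$ is therefore a neck $F\times S^1$ with an extremal non-torsion $\spinc$
structure.

We close with two consequences of Theorem \ref{Theorem:1}. Every closed
hyperbolic 4-manifold commensurable with $X$ has a symplectic finite cover.
Moreover $X$ is a symplectic Einstein 4-manifold which is not homotopy
equivalent to a K\"ahler surface, by \cite{CT}. We do not know whether every
closed hyperbolic 4-manifold has a symplectic finite cover.

\end{document}
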